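# The Frobenius Light Cone of Strongly Long-Range Spin Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spreading of operators in Frobenius norm for qubits on $\mathbb Z^d$ with two-body interactions bounded by $r^{-\alpha}$. Equivalently, we study out-of-time-order correlators at infinite temperature. The exponent of the light cone is known for $\alpha>d$ and for $\alpha<d/2$. We determine it in the regime $d/2<\alpha\le d$. For $\alpha<d$, the least time in which an operator can travel distance $r$ is $(\log r)^{\Delta+o(1)}$, where $\Delta=1/\log_2(d/\alpha)>1$. For $\alpha=d$ it is $\exp((\log r)^{1/2+o(1)})$.

The best previous lower bounds, by Shou, Le, Upadhyaya, Mooney and Gorshkov [16], are sublogarithmic throughout this regime, and constant for $\alpha\le 3d/4$. Our result rules out fast scrambling for every $\alpha>d/2$, which is the optimal range. It also shows that the exponent predicted for chaotic systems by Zhou et al. [18] bounds every Hamiltonian in the class, including time-dependent ones.

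## 1. Introduction and Main results

The Lieb–Robinson theorem [13] limits the speed at which a local operator spreads through a quantum spin system. It controls the operator norm of a commutator, and hence the worst initial state. For typical states the relevant quantity is the normalized Frobenius norm. Its square is the out-of-time-order correlator at infinite temperature, a standard measure of scrambling. It also limits state transfer through qubits that have not been initialized [17]. For interactions that decay like $r^{-\alpha}$ in dimension $d$, the two norms have very different light cones [17].

A system is a *fast scrambler* if operators spread through it in time logarithmic in its size [15]. Kuwahara and Saito [11] asked which values of $\alpha$ forbid this. They proved that the scrambling time is polynomial in the distance when $\alpha>d$. The optimal exponent $\min\{\alpha-d,1\}$ was found by Chen and Lucas [6] for $d=1$, and by Shou et al. [16] for all $d$. At the other end, logarithmic time or less is achievable when $\alpha\le d/2$ [16].

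In between lies the regime $d/2<\alpha\le d$, where the interactions are square-summable but not summable. It contains dipolar interactions in three dimensions. Zhou, Xu, Chen, Guo and Swingle [18] argued that dephasing makes a chaotic system behave like long-range first passage percolation [5, 8] with rates $r^{-2\alpha}$. This predicts the scrambling time $(\log r)^{\Delta}$ for $\alpha<d$, and $\exp(\Theta(\sqrt{\log r}))$ for $\alpha=d$. For a general Hamiltonian, however, amplitudes may add coherently, and much less was proved. The lower bounds of [16] are a constant for $\alpha\le 3d/4$, $(\log r)^{\alpha/d}$ for $3d/4<\alpha<d$, and $\log r/\log\log r$ for $\alpha=d$. None of them excludes fast scrambling.

In this paper we prove that the predicted exponents are the optimal ones over all Hamiltonians, in the whole regime. We give a tail bound for the commutator that is uniform in the volume, and a protocol that matches it.

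We first define the model and state the results. Section 2 contains the main induction and the proof of the tail bound. Section 3 proves the short-time estimates from which the induction starts, and Section 4 gives the protocol. Some standard Fourier estimates are deferred to Appendix A.

### 1.1. Preliminaries and the Model

**Power-law Hamiltonians.** We place a qubit on each site of a finite set $\Lambda\subset\mathbb Z^d$. Distances are measured in the maximum norm, and $B(x,r)$ is the closed ball. A *power-law Hamiltonian* is a piecewise continuous family
$$H(t)=\sum_{\{u,w\}}h_{uw}(t)+\sum_u h_u(t),\qquad \|h_{uw}(t)\|\le |u-w|^{-\alpha},$$
with arbitrary on-site terms $h_u$. We call a pair $\{u,w\}$ an *edge* of length $|u-w|$. It is *present* in a time interval if its term does not vanish identically there. *Deleting* an edge means setting its term to zero.

Let $U(t,s)$ be the propagator and $\Phi_{s,t}(X)=U(t,s)^\dagger XU(t,s)$. Then $\Phi_{s,t}=\Phi_{s,s'}\circ\Phi_{s',t}$. For two Hamiltonians, Duhamel's formula reads
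$$\Phi^{H}_{s,t}(X)-\Phi^{H'}_{s,t}(X)=i\int_s^t\Phi^H_{s,s'}\Big(\big[H(s')-H'(s'),\Phi^{H'}_{s',t}(X)\big]\Big)\,ds'.\tag{1.1}$$

**Admissible Hamiltonians.** Let $\sigma_u^1,\sigma_u^2,\sigma_u^3$ be the Pauli matrices at $u$. We write $\sigma_u$ for any one of them. A *two-body operator* is a combination of the products $\sigma_u^p\sigma_w^{p'}$, $u\ne w$, with coefficients in $[-1,1]$. We call $H$ *admissible* if each $H(t)$ is a two-body operator whose coefficients on $\{u,w\}$ have modulus at most $|u-w|^{-\alpha}$.

Every power-law Hamiltonian becomes admissible in the interaction picture of all its one-site components. This change of picture only rotates single-site operators. So it suffices to prove commutator bounds for admissible $H$ and for a Pauli matrix as the evolved operator.

**Terminology.** The normalized Frobenius norm is given by $\|X\|_2^2=2^{-|\Lambda|}\operatorname{tr}X^\dagger X$. Two operators are *$\eta$-close* if their difference has Frobenius norm at most $\eta$. The word *norm* on its own means the operator norm, and a *contraction* has norm at most one.

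As in [16], the *scrambling time* $T(r)$ is the infimum of all $t$ for which $\|[\Phi_{0,t}(A),B]\|_2\ge 1/2$ holds for some $\Lambda$, some power-law Hamiltonian, and some single-site Hermitian contractions $A,B$ at distance at least $r$. We set
$$a=\alpha-\frac d2,\qquad \gamma=\log_2\frac d\alpha,\qquad \Delta=\frac1\gamma\quad(\text{if }\alpha<d).$$
From now on $d/2<\alpha\le d$, so that $0<a\le d/2$ and $0\le\gamma<1$.

| | $d/2<\alpha\le 3d/4$ | $3d/4<\alpha<d$ | $\alpha=d$ |
|---|---|---|---|
| Lower bound [16] | $c$ | $c(\log r)^{\alpha/d}$ | $c\log r/\log\log r$ |
| **Lower bound, Corollary 1.3** | $(\log r)^{\Delta-o(1)}$ | $(\log r)^{\Delta-o(1)}$ | $e^{c\sqrt{\log r/\log\log r}}$ |
| **Upper bound, Theorem 1.2** | $C(\log r)^{\Delta}$ | $C(\log r)^{\Delta}$ | $e^{C\sqrt{\log r}}$ |
| Upper bound [6, 16] | $C(\log r)^{\Delta+\alpha/d}$ | $C(\log r)^{\Delta+\alpha/d}$ | $r^{o(1)}$ |

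*Table 1. Bounds on $T(r)$. The rows with bold labels are proved here.*

### 1.2. Our results

**Theorem 1.1 (Tail Bound for Commutators).** *Let $d/2<\alpha\le d$ and $\varepsilon>0$. There is a constant $C=C(d,\alpha,\varepsilon)$ such that the following holds for every $\Lambda$, every power-law Hamiltonian, and all $t\ge3$ and $r\ge1$. If $A$ is a contraction on a site $x$, and $B$ is a contraction supported on sites at distance at least $r$ from $x$, then*
$$\|[\Phi_{0,t}(A),B]\|_2\le C\,e^{\psi(t)}\,r^{-a+\varepsilon},\qquad \psi(t)=\begin{cases}t^{\gamma+\varepsilon}&\text{if }\alpha<d,\\ C(\log t)^2\log\log t&\text{if }\alpha=d.\end{cases}$$

Times $t<3$ are covered by switching the Hamiltonian off early. In the other direction we have the following.

**Theorem 1.2 (Protocol).** *For $r\ge2$, we have $T(r)\le C(\log r)^\Delta$ if $d/2<\alpha<d$, and $T(r)\le\exp(C\sqrt{\log r})$ if $\alpha=d$.*

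The two theorems immediately give the light cone.

**Corollary 1.3 (Frobenius Light Cone).** *If $d/2<\alpha<d$, then $T(r)=(\log r)^{\Delta+o(1)}$ as $r\to\infty$. If $\alpha=d$, then for large $r$*
$$c\sqrt{\log r/\log\log r}\le\log T(r)\le C\sqrt{\log r}.$$
*In particular, $T(r)/\log r\to\infty$ for every $\alpha>d/2$.*

We do not know whether the $o(1)$ and the factor $\sqrt{\log\log r}$ can be removed.

To prove Theorem 1.1, we track how sensitive an evolved operator is to a perturbation that acts on all sites at once. By concentration, an operator on a ball of radius $R$ has sensitivity about $R^{d/2}$. The edges longer than $R$ form a perturbation of strength $R^{-a}$. This suggests that the sensitivity $D(t)$ at time $t$ obeys
$$D(t)\lesssim R^{d/2}+R^{-a}\max_s D(s)D(t-s).$$
Recursions of this kind are closed by the concavity of $t^\gamma$. They come from the longest-edge arguments of Trapman [19] and Biskup [4] for long-range percolation, and from their versions for first passage and scale-free percolation [5, 12]. There the product is supplied by the BK inequality, which is not available here. We also need square-root cancellation in sums of strongly dependent operators. We obtain the cancellation from Bernstein's inequality, by measuring sensitivity as a bandwidth. We obtain the product by repeatedly deleting the long edges around a growing ball.

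Several other ingredients are borrowed. Treating long edges in the interaction picture goes back to [7]. Concentration and clipping of two-body operators were used for Frobenius light cones in [6, 16]. Frequency tails are bounded by complex conjugations as in [1]. Approximation by polynomials outside a small exceptional set is familiar from circuit complexity [2].

**Constants and cited inequalities.** Constants $c,C>0$ may change from line to line. Unless stated otherwise they depend only on $d$ and $\alpha$. We use two published inequalities.

The first is hypercontractivity [14]. For a two-body operator $V$ and $p\ge2$, the normalized Schatten norms satisfy
$$\|V\|_p\le(p-1)\|V\|_2.\tag{1.2}$$
The second is the finite-range Lieb–Robinson bound [10, 13]. If $H$ is admissible with no edge longer than $\rho$, and $B$ is supported at distance at least $r$ from $x$, then
$$\|[\Phi_{s,t}(\sigma_x),B]\|\le2\|B\|\exp\big(C\rho^d(t-s)-r/\rho\big).\tag{1.3}$$

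## 2. Lower Bounds for the Scrambling Time

In Sections 2 and 3 all Hamiltonians are admissible. The number $N$ is an upper bound for both the cardinality and the diameter of $\Lambda$, and is always assumed to be sufficiently large.

**Definition 2.1 (Probes and Tails).** A *probe* is a two-body operator
$$G=\sum_{\{u,w\}}g_{uw}\sigma_u^{p_u}\sigma_w^{p_w}\qquad\text{with}\qquad\sum_wg_{uw}^2\le1\ \text{ for all }u.$$
The index $p_u$ depends only on the site, so $G$ is diagonal in a product basis. In this basis, the *frequency* of the matrix entry $(\xi,\xi')$ is $G(\xi)-G(\xi')$. We let $\operatorname{tail}_K(X)$ be the Frobenius norm of the part of $X$ whose frequencies exceed $K$ in modulus.

We say that $\mathcal B(\tau,q,L)$ holds if
$$\operatorname{tail}_q(\Phi_{s,t}(\sigma_x))\le e^{-L}$$
for all $\Lambda$ as above, all admissible $H$, all probes, all Pauli matrices $\sigma_x$, and all $0\le t-s\le\tau$.

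Label the sites by distinct binary strings of length $\lceil\log_2N\rceil$. Group the terms of $H$ by the first bit in which their two endpoints differ, and by the Pauli matrices at the endpoints with bit $0$ and bit $1$. This splits $H$ into $O(\log N)$ parts, each diagonal in a fixed product basis. Since $\sum_{|w|>\rho}|w|^{-2\alpha}\le C\rho^{-2a}$, we obtain the following fact.

> **(P)** The part of $H(t)$ on any set of edges longer than $\rho$ is $C\rho^{-a}$ times a sum of $O(\log N)$ probes that use only these edges.

The next lemma collects the rules for working with tails. Part (ii) is Bernstein's inequality. The proof is in Appendix A.

**Lemma 2.2.** *Let $G$ be a probe and $K,L\ge1$.*

1. *$\|[G,X]\|_2\le K\|X\|_2+N^2\operatorname{tail}_K(X)$.*
2. *If $\operatorname{tail}_K(X)\le\eta$ and $X$ is $\eta$-close to an operator of norm at most $b$, then $[G,X]$ is $2N^2\eta$-close to an operator of norm at most $CKb$.*
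3. *If $X_1,\dots,X_m$ are contractions with $\operatorname{tail}_K(X_i)\le\eta$, then $\operatorname{tail}_{2mK}(X_1\cdots X_m)\le C^m\eta$.*
4. *Let $W$ be the unitary generated over a time $T$ by piecewise continuous Hermitian operators $V(s)$ of norm at most $N^3$. Suppose that $\operatorname{tail}_K(V(s))\le\eta$, and that $[G,V(s)]$ is $\eta$-close to an operator of norm at most $K$. Then $\operatorname{tail}_{CK(T+1)L}(W)\le2TN^3\eta+Ce^{-L}$.*
5. *Every two-body operator $V$ is $N^3e^{-L}$-close to an operator of norm at most $CL\|V\|_2$. Every contraction $X$ satisfies $\operatorname{tail}_{CL\|G\|_2}(X)\le2e^{-L}$.*

We refer to these parts as (i)–(v). We also need three estimates that are proved in Section 3. In them, $v=v(L)$ is a sufficiently large fixed power of $L$.

**Lemma 2.3 (Confinement).** *Let $L\ge\log N$, $\rho\ge1$ and $0\le t-s\le L$. Let $A$ be a contraction supported in $B(y,r)$. Suppose that no edge longer than $\rho$ which meets $B(y,r+v\rho)$ is present in $[s,t]$. Then $\Phi_{s,t}(A)$ is $e^{-L}$-close to a contraction supported in $B(y,r+v\rho)$.*

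Let $\Phi^{\le R}$ denote the evolution in which all edges longer than $R$ are deleted.

**Lemma 2.4 (Expansion in Long Edges).** *Let $\log N\le L\le N$, $0\le t-s\le L$, $q\ge1$ and $R^a\ge qL^3$. Suppose that $\operatorname{tail}_q(\Phi^{\le R}_{s',t'}(\sigma_u))\le e^{-L}$ for all probes, all $\sigma_u$ and all $s\le s'\le t'\le t$. Let $\rho\ge R$ bound the lengths of the edges present in $[s,t]$.*

*Then for every integer $1\le n\le cL/\log N$, the operator $\Phi_{s,t}(\sigma_x)$ is $2e^{-n}$-close to a linear combination (an integral) of products of at most $2n$ contractions. The coefficients have total modulus at most $N^{4n}$. Each contraction is supported in a ball $B(y,vR)$ with $|y-x|\le3Lv\rho$, and has $\operatorname{tail}_q\le2e^{-L}$ for every probe.*

**Lemma 2.5 (Initial Bound).** *If $\log N\le L\le N^{1/3}$, then $\mathcal B((\log L)^{-5},L^C,L)$ holds.*

### 2.1. The inductive step

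Our main step multiplies the time by $k$, at the cost of multiplying $\log q$ by only $O(k^\gamma)$.

**Proposition 2.6 (Extending the Time).** *For every integer $k\ge2$ there is a constant $C_k$ such that the following holds for large $N$. If $(\log N)^{C_k}\le L\le N$, $\tau\le L$ and $q\ge1$, then*
$$\mathcal B(\tau,q,L)\quad\Longrightarrow\quad\mathcal B\Big(k\tau,\ L^{C_k}q^{k^\gamma d/(2a)},\ L(\log N)^{-C_k}\Big).$$

For the rest of this subsection we assume $\mathcal B(\tau,q,L)$, and constants may depend on $k$. We use the following shorthand.

- A number is *negligible* if it is at most $\exp(-L/(\log N)^C)$. An operator is negligible if its Frobenius norm is.
- We write $b\lesssim b'$ if $b\le L^Cb'$.
- We write $X\prec b$ if $X$ is the sum of a negligible operator and an operator of norm $\lesssim b$.
- We write $\operatorname{bw}_G(X)\lesssim K$, for *bandwidth*, if $\operatorname{tail}_{L^CK}(X)$ with respect to $G$ is negligible.

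The hidden constants are enlarged a number of times that depends only on $k$, and $C_k$ is chosen last. In particular, $N^C$ times a negligible quantity is negligible. The relation $\prec$ is invariant under unitary conjugation and, by convexity, under averaging.

Put $R=(qL^3)^{1/a}$ and $M=3Lv$. For $m\ge1$ let
$$R_m=R^{m^\gamma},\qquad D_m=R_m^{d/2}.$$
By concavity, $m^\gamma+n^\gamma\le2^{1-\gamma}(m+n)^\gamma=\frac{2\alpha}d(m+n)^\gamma$. Hence
$$D_mD_nR_{m+n}^{-a}\le D_{m+n}.\tag{2.1}$$
This inequality is what determines the exponent $\gamma$.

We may start at time $0$. Let $t_i=i\tau$, and call $[t_{i-1},t_i]$ *slab $i$*. A *block with centre $y$* is a contraction supported in $B(y,vR)$. Apply Lemma 2.4 with $n=\lfloor L/(\log N)^{C'}\rfloor$ for a large $C'$, and then Lemma 2.2(iii). This gives the following reduction.

> **(R)** Let $s_0\le t_{j-1}$, let $s$ lie in slab $j$, and let $\rho\ge R$ bound the edge lengths in that slab. Suppose that $K\ge1$ and that $\operatorname{bw}_G(\Phi_{s_0,t_{j-1}}(A))\lesssim K$ for all blocks $A$ with centre in $B(u,M\rho)$. Then $\operatorname{bw}_G(\Phi_{s_0,s}(\sigma_u))\lesssim K$.

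The next definition describes a region that has been cut off from the probe and from long edges.

**Definition 2.7 (Profiles and Shielding).** Let $1\le h\le j\le k$. A *profile on $[h,j]$* consists of two positive non-increasing sequences $(\nu_i)$ and $(\ell_i)$, indexed by $h\le i\le j$, such that
$$\ell_i\ge R_{j+1-i},\qquad\qquad\nu_i\ge\nu_{i'}D_{i'-i}\,\ell_i^{-a}\quad\text{for }i<i'.\tag{2.2}$$
The pair $(H,G)$ is *shielded at $x$* by the profile if

- for each $i$, no edge longer than $\ell_i$ which meets $B(x,2^jM\ell_i)$ is present in slab $i$, and
- no edge of $G$ meets $B(x,2^jM\ell_h)$.

Shielding persists if we delete edges from $H$ or $G$. It also persists if we restrict the profile to $[h,i]$. By (2.1), the sequences $\nu_i=D_{j-i}$ and $\ell_i=R_{j-i}$ form a profile on $[h,j-1]$, which we call the *standard profile*.

**Cutting around a point.** Let $h<j$, and let $(\nu',\ell')$ be a profile on $[h,j-1]$. Given $y$, delete from $H$ and $G$ exactly those edges that violate shielding at $y$. Call the results $H^0$ and $G^0$, and let $\Phi^0$ be the evolution of $H^0$.

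For $s$ in slab $i$ and $\rho'$ a power of two, let $V_{\rho'}(s)$ be the part of $H(s)-H^0(s)$ on edges with length in $(\rho'/2,\rho']$. If $V_{\rho'}(s)\ne0$, then $\rho'>\ell_i'$ and $V_{\rho'}(s)$ is supported in $B(y,2^jM\rho')$. Summing squared coefficients gives
$$\|G-G^0\|_2\lesssim(\ell_h')^{d/2},\qquad\|V_{\rho'}(s)\|_2\lesssim(\ell_i')^{d/2}(\rho')^{-a}.\tag{2.3}$$

**Lemma 2.8.** *In this situation, let $s_0$ lie in slab $h$ and let $K\ge1$. Suppose that $\|G-G^0\|_2\lesssim K$. Suppose also that for all $\rho'$ and all $s\in[s_0,t_{j-1}]$, the operator $X=\Phi^0_{s_0,s}(V_{\rho'}(s))$ satisfies $\operatorname{bw}_{G^0}(X)\lesssim K$ and $[G^0,X]\prec K$. Then $\operatorname{bw}_G(\Phi_{s_0,t_{j-1}}(A))\lesssim K$ for every block $A$ with centre $y$.*

*Proof.* In the interaction picture,
$$\Phi_{s_0,t_{j-1}}(A)=W^\dagger\,\Phi^0_{s_0,t_{j-1}}(A)\,W,$$
where $W$ is generated by $\sum_{\rho'}\Phi^0_{s_0,s}(V_{\rho'}(s))$. This sum has $O(\log N)$ terms, so Lemma 2.2(iv) gives $\operatorname{bw}_{G^0}(W)\lesssim K$.

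Apply Lemma 2.3 to $H^0$ in the slabs $j-1,\dots,h$ in turn. This is allowed, because the radius reached in slab $i$ is at most $vR+v\sum_{i'\ge i}\ell'_{i'}\le M\ell_i'$. So, up to a negligible error, $\Phi^0_{s_0,t_{j-1}}(A)$ is supported in $B(y,M\ell_h')$ and commutes with $G^0$.

By Lemma 2.2(iii), $\Phi_{s_0,t_{j-1}}(A)$ has bandwidth $\lesssim K$ for $G^0$. By Lemma 2.2(v), it has bandwidth $\lesssim K$ for $G-G^0$. These two probes are diagonal in the same basis, so their frequencies add. ∎

The following lemma takes the place of the BK inequality. Its two parts are proved together. Part (a) bounds the largest frequency, which may be caused by a very weak long edge. Part (b) shows that such an edge contributes to a commutator only in proportion to its strength.

**Lemma 2.9 (Shielded Operators).** *Let $(H,G)$ be shielded at $x$ by a profile $(\nu,\ell)$ on $[h,j]$, and put*
$$f(\rho,i)=\rho^a\,\nu_h/\nu_i.$$
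*Let $s_0$ lie in slab $h$ and let $s\ge s_0$ lie in slab $j$. Let $\rho\ge\ell_j$, and let $V$ be a two-body operator supported in $B(x,M\rho)$. Let $F$ be the maximum of $f(\rho,j)$ and of all $f(\rho',i)$ such that $h<i\le j$ and $\rho'>\ell_i$ is the length of an edge present in slab $i$. Then*

*(a) $\operatorname{bw}_G(\Phi_{s_0,s}(V))\lesssim F$;*

*(b) $[G,\Phi_{s_0,s}(V)]\prec f(\rho,j)\,\|V\|_2$.*

Before the proof we record a consequence. Suppose that we cut around $y$ with a profile $(\nu',\ell')$ on $[h,j-1]$, and that $s$ lies in slab $i\le j-1$. Apply (b) to $(H^0,G^0)$ on $[h,i]$, with $2^j\rho'$ in place of $\rho$. By (2.3), the powers of $\rho'$ cancel:
$$[G^0,\Phi^0_{s_0,s}(V_{\rho'}(s))]\prec(\ell_i')^{d/2}\,\nu_h'/\nu_i'.\tag{2.4}$$
This uses (b) only on intervals shorter than $[h,j]$.

*Proof of Lemma 2.9.* We use induction on $j-h$. For each value we prove (a) first and then (b).

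*Part (a).* If $j=h$, then $\mathcal B(\tau,q,L)$ and Lemma 2.2(iii) give bandwidth $\lesssim q\le R^a\le F$.

Let $j>h$. If slab $j$ contains an edge longer than $\rho$, we increase $\rho$ to the length of the longest one. This does not change $F$. By Lemma 2.2(iii) and (R), it suffices to prove that $\operatorname{bw}_G(\Phi_{s_0,t_{j-1}}(A))\lesssim F$ for each block $A$ with centre $y\in B(x,2M\rho)$.

Call $i\in[h,j-1]$ *open* if $\ell_i<\rho$, and *closed* otherwise. Every closed index is smaller than every open one. Put $\lambda=\nu_j\rho^{-a}$, so that $f(\rho,j)=\nu_h/\lambda$. Define
$$(\nu_i',\ell_i')=\begin{cases}(\lambda D_{j-i},\,R_{j-i})&\text{if $i$ is open},\\(\nu_i,\,\ell_i)&\text{if $i$ is closed}.\end{cases}$$
For open $i$, (2.2) gives $\nu_i\ge\nu_jD_{j-i}\ell_i^{-a}\ge\lambda D_{j-i}$. Hence $\nu'\le\nu$. Also $\ell'\le\ell$, so both new sequences are non-increasing. The second inequality of (2.2) holds for open $i$ by (2.1), and for closed $i$ because $\nu'\le\nu$. So $(\nu',\ell')$ is a profile on $[h,j-1]$. We cut around $y$ with this profile and check the hypotheses of Lemma 2.8 for $K=F$.

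If $i$ is closed, then $|y-x|\le2M\ell_i$, and so $B(y,2^{j-1}M\ell_i)\subseteq B(x,2^jM\ell_i)$. Thus nothing is deleted in a closed slab, and $G^0=G$ if $h$ is closed. If $h$ is open, then (2.3) gives
$$\|G-G^0\|_2\lesssim D_{j-h}=\nu_h'/\lambda\le F.$$

Now let $s'$ lie in an open slab $i$, suppose that $V_{\rho'}(s')\ne0$, and put $X=\Phi^0_{s_0,s'}(V_{\rho'}(s'))$. By (2.4),
$$[G^0,X]\prec D_{j-i}\,\frac{\nu_h'}{\lambda D_{j-i}}\le\frac{\nu_h}\lambda\le F.$$

It remains to bound the bandwidth of $X$. For $i=h$ it is $\lesssim q\le F$. For $i>h$ we use the old profile on $[h,i]$, which still shields $(H^0,G^0)$ at $x$. The operator $V_{\rho'}(s')$ is supported in $B(x,M\rho'')$, where $\rho''=2^{j+1}\max\{\rho,\rho'\}\ge\ell_i$. By induction,
$$\operatorname{bw}_{G^0}(X)\lesssim\max\{f(\rho'',i),F\}.$$
If $\rho'\le2\rho$, then $f(\rho'',i)\lesssim f(\rho,i)\le f(\rho,j)\le F$. Otherwise slab $i$ of $H$ contains an edge longer than $\rho'/2>\rho>\ell_i$, and again $f(\rho'',i)\lesssim F$. Lemma 2.8 now proves (a).

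*Part (b).* For $h<i\le j$ and $\rho'$ a power of two, the *class* $(\rho',i)$ consists of the edges of slab $i$ that are longer than $\ell_i$ and have length in $(\rho'/2,\rho']$. Call a non-empty class *heavy* if $f(\rho',i)>f(\rho,j)$. There are $O(\log N)$ heavy classes.

Let $H_0$ be $H$ with all heavy classes deleted. Restore them one at a time, in increasing order of $f$, to obtain $H_1,H_2,\dots$ and finally $H$. Put $X_m=\Phi^{H_m}_{s_0,s}(V)$. Every pair $(H_m,G)$ is shielded at $x$.

By (a), $\operatorname{bw}_G(X_0)\lesssim f(\rho,j)$. By Lemma 2.2(v), $X_0\prec\|V\|_2$. So Lemma 2.2(ii) gives $[G,X_0]\prec f(\rho,j)\|V\|_2$.

Let $(\rho',i)$ be the $m$-th heavy class. By (a) and the choice of the order,
$$\operatorname{bw}_G(X_m-X_{m-1})\lesssim f(\rho',i)=(\rho')^a\,\nu_h/\nu_i.$$
For $s'$ in slab $i$, fact (P) writes $H_m(s')-H_{m-1}(s')$ as $C(\rho')^{-a}$ times a sum of $O(\log N)$ probes $G'$. Their edges are longer than $\ell_i$, so they avoid $B(x,2^jM\ell_i)$. Hence $(H_{m-1},G')$ is shielded at $x$ by the profile restricted to $[i,j]$.

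Since $i>h$, the induction hypothesis gives, for $s'\le s$,
$$[G',\Phi^{H_{m-1}}_{s',s}(V)]\prec\rho^a(\nu_i/\nu_j)\|V\|_2.$$
By (1.1),
$$X_m-X_{m-1}\prec(\rho')^{-a}\rho^a(\nu_i/\nu_j)\|V\|_2.$$
We multiply this by the bandwidth, using Lemma 2.2(ii). The factors involving $\rho'$ and $\nu_i$ cancel, which leaves $[G,X_m-X_{m-1}]\prec f(\rho,j)\|V\|_2$. Summing over $m$ proves (b). ∎

*Proof of Proposition 2.6.* We show by induction on $j\le k$ that $\operatorname{bw}_G(\Phi_{0,s}(\sigma_u))\lesssim D_k$ for all $H$, $G$, $\sigma_u$ and all $s$ in slab $j$. For $j=1$ this holds because $q\le R^a\le D_k$.

For $j>1$, by (R) it suffices to treat a block at time $t_{j-1}$. We cut around its centre with the standard profile on $[1,j-1]$. Then $\|G-G^0\|_2\lesssim D_{j-1}$ by (2.3), and the right side of (2.4) equals $D_{j-1}$. The bandwidths required in Lemma 2.8 are $\lesssim D_k$, by the induction hypothesis for $(H^0,G^0)$ and Lemma 2.2(iii). So Lemma 2.8 applies with $K=D_k$.

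Since $D_k=(qL^3)^{k^\gamma d/(2a)}$, the proposition follows. ∎

### 2.2. Proof of the tail bound

We first iterate Proposition 2.6, starting from Lemma 2.5.

**Corollary 2.10.** *For large $N$, the property $\mathcal B(t,q,(\log N)^2)$ holds in the following two cases.*

*(i) $\alpha<d$, $1\le t\le(\log N)^\Delta$ and $\log q=t^\theta(\log\log N)^{C}$. Here $\theta>\gamma$ is fixed and $C$ depends on $\theta$.*

*(ii) $\alpha=d$, $1\le t\le e^{\sqrt{\log N}}$ and $\log q=C(\log t+\log\log N)^2\log\log N$.*

*Proof.* Put $\beta=k^\gamma d/(2a)\ge1$. Start from Lemma 2.5 with $L=L_0$ and $\tau_0=(\log L_0)^{-5}$. After $S$ applications of Proposition 2.6, we reach time $k^S\tau_0$ with
$$L_S=L_0(\log N)^{-C_kS},\qquad\log q\le\beta^S(C+C_kS)\log L_0.$$

For (i), fix $k$ with $\beta\le k^\theta$. Take $L_0=\exp((\log\log N)^3)$ and $S=\lceil\log_k(t/\tau_0)\rceil=O(\log\log N)$. Then $L_S\ge\sqrt{L_0}$, which exceeds every fixed power of $\log N$. So the hypotheses of the proposition hold at every step. The claim follows from $\beta^S\le(kt/\tau_0)^\theta$.

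For (ii), take $k=2$, so that $\beta=1$. Let $S=\lceil\log_2(t(\log N)^3)\rceil$ and $L_0=(\log N)^{(C_2+2)(S+1)}$. Then $L_0\le N^{1/3}$, $\tau_0\ge(\log N)^{-3}$ and $L_S\ge\max\{2^S,(\log N)^{C_2+2}\}$. So the hypotheses hold again, and $\log q\le CS^2\log\log N$. ∎

*Proof of Theorem 1.1.* We may assume that $H$ is admissible and $A=\sigma_x$. We may also assume that $r$ is large, and that $t\le(\log r)^\Delta$ if $\alpha<d$ and $t\le e^{\sqrt{\log r}}$ if $\alpha=d$. Otherwise the claimed bound exceeds $2$ for a suitable $C$. In particular $t=r^{o(1)}$.

Fix a small $\delta>0$, put $\rho_0=r^{1-\delta}$, and consider $\rho\ge\rho_0$. Let
$$\Lambda_\rho=\Lambda\cap B(x,\rho^{d+3}),\qquad N=(3\rho^{d+3})^d\ge r.$$
By (1.1) and (1.3), deleting all edges not contained in $\Lambda_\rho$ changes each of $\Phi^{\le\rho}_{0,t}(\sigma_x)$ and $\Phi^{\le2\rho}_{0,t}(\sigma_x)$ by at most $e^{-\rho}$ in norm.

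Apply Corollary 2.10 in $\Lambda_\rho$, with $\theta=\gamma+\varepsilon/2$ in case (i). The resulting $q$ satisfies $q\le e^{\psi(t)}\rho^\delta$. Indeed, in case (i), either $t^{\varepsilon/2}\ge(\log\log N)^C$ and then $\log q\le\psi(t)$, or $\log q=o(\log N)$. In case (ii) the same alternative holds, according to whether or not $\log N\le(\log t)^3$.

By (1.1), fact (P) and Lemma 2.2(i),
$$\big\|\Phi^{\le2\rho}_{0,t}(\sigma_x)-\Phi^{\le\rho}_{0,t}(\sigma_x)\big\|_2\le Ct\rho^{-a}q\log N+2e^{-\rho}\le Ce^{\psi(t)}\rho^{-a+2\delta}.$$
We sum this over $\rho=2^i\rho_0$ for $i\ge0$. For small $\delta$, the sum shows that $\Phi_{0,t}(\sigma_x)$ is $Ce^{\psi(t)}r^{-a+\varepsilon}$-close to $\Phi^{\le\rho_0}_{0,t}(\sigma_x)$.

Finally, apply Lemma 2.3 in $\Lambda_{\rho_0}$ with $L=t+(\log N)^2=r^{o(1)}$. It shows that $\Phi^{\le\rho_0}_{0,t}(\sigma_x)$ is $r^{-a}$-close to an operator supported within distance $v\rho_0<r$ of $x$. That operator commutes with $B$. ∎

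## 3. Bounds for Short Times

In this section we prove Lemmas 2.3, 2.4 and 2.5. The argument does not use Sections 2.1 and 2.2.

The obstacle is that the field felt by a spin is not bounded uniformly in $N$, although it is small in most states. We therefore allow errors of small rank. Let $\mathsf D=2^{|\Lambda|}$. An operator is *$(\eta,\kappa)$-small* if it is the sum of an operator of norm at most $\eta$ and an operator of rank at most $\kappa\mathsf D$.

A two-body operator with one Pauli type per site is a function $G(\xi)=\sum_{\{u,w\}}g_{uw}\xi_u\xi_w$ on $\{\pm1\}^\Lambda$. Its *fields* are $\phi_u(\xi)=\sum_wg_{uw}\xi_w$. If $\xi$ and $\xi'$ differ exactly on the set $S$, then
$$|G(\xi)-G(\xi')|=\frac12\Big|\sum_u(\xi_u-\xi_u')\big(\phi_u(\xi)+\phi_u(\xi')\big)\Big|\le\sum_{u\in S}\big(|\phi_u(\xi)|+|\phi_u(\xi')|\big).\tag{3.1}$$

### 3.1. Approximation up to small rank

**Lemma 3.1.** *There is a constant $C_0$ with the following property. Let $L\ge\log N$ and $0\le t-s\le(\log N)^{-4}$, and let $\rho\ge1$ bound the edge lengths. Then there is an operator $P$ such that $\Phi_{s,t}(\sigma_x)-P$ is $(e^{-L},e^{-L})$-small. Moreover, $P$ is a combination of Pauli strings that each act on at most $L^{C_0}$ sites, all in $B(x,L^{C_0}\rho)$.*

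The operator $P$ will be a Taylor polynomial. To control it we need a measure of size that tolerates errors of small rank. Let $\varsigma_1(X)\ge\varsigma_2(X)\ge\cdots$ be the singular values of $X$. For $0<\kappa<1$ put
$$\mu_\kappa(X)=\frac1\kappa\int_0^\kappa\log^+\varsigma_{\lceil\theta\mathsf D\rceil}(X)\,d\theta.$$
This quantity has three properties.

- **(M1)** $X$ is $(e^{\mu_\kappa(X)},\kappa)$-small.
- **(M2)** If $X-Y$ is $(\eta,\kappa')$-small, then $\mu_\kappa(X)\le\mu_\kappa(Y)+\eta+(\kappa'/\kappa)\log^+\|X\|$.
- **(M3)** If $G$ is Hermitian and all frequencies of $X$ with respect to $G$ lie in $[-K,K]$, then $\mu_\kappa(e^{izG}Xe^{-izG})\le\mu_\kappa(X)+K|z|$ for all $z\in\mathbb C$.

Property (M1) follows from the singular value decomposition. Property (M2) follows from Weyl's inequality $\varsigma_{i+n}(X)\le\varsigma_i(Y)+\eta$, where $n\le\kappa'\mathsf D$ is the rank of the low-rank part.

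For (M3), the $j$-th exterior power of $e^{izG}Xe^{-izG}$ is a finite sum $\sum_\omega e^{i\omega z}X_\omega$ with $|\omega|\le jK$. Its norm is constant on the real axis. By the Phragmén–Lindelöf principle, its norm is at most $e^{jK|z|}\|\wedge^jX\|$. Moreover,
$$\sum_{i\le n}\log^+\varsigma_i(X)=\max_{0\le j\le n}\log\|\wedge^jX\|.$$
This proves (M3) when $\kappa\mathsf D$ is an integer. The general case follows by linear interpolation of $\kappa\mu_\kappa$.

*Proof of Lemma 3.1.* **Step 1: Discretization.** Split $H$ into $O(\log N)$ diagonal parts as in Section 2. Divide $[s,t]$ into $\lceil e^{CL}\rceil$ intervals of length $\delta$. On each interval, replace the propagator by the product of the propagators of the parts. The error per interval is at most $\delta^2N^C$.

So $\Phi_{s,t}(\sigma_x)$ is within $e^{-L}/2$ in norm of $A_I(1)$, where
$$A_0(z)=\sigma_x,\qquad A_j(z)=e^{iz\delta G_j}A_{j-1}(z)e^{-iz\delta G_j}\quad(1\le j\le I).$$
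Here each $G_j$ is admissible and has one Pauli type per site. Furthermore $I\le e^{CL}$ and $I\delta\le C(\log N)^{-3}$.

Put $\Omega=N^2$. Then $\|A_j(z)\|\le e^\Omega$ for $|z|\le8$. For $|z|\le2$, a single conjugation increases norms by a factor of at most $2$.

**Step 2: Good configurations.** We claim that for each $j$, all but a fraction $e^{-L^4}$ of the configurations $\xi$ satisfy
$$\sum_{u\in S}|\phi_u(\xi)|\le\tfrac12|S|\log N+L^C\qquad\text{for all }S\subseteq\Lambda,\tag{3.2}$$
where the $\phi_u$ are the fields of $G_j$.

Put $\ell=L^{4/a}$. Write $\phi_u=\phi_u'+\phi_u''$, where $\phi_u'$ comes from the edges of length at most $\ell$. For uniformly random $\xi$, Hoeffding's inequality gives
$$\mathbb P(|\phi_u''|>1)\le2e^{-cL^8},\qquad\mathbb P\big(|\phi_u'|>\tfrac12\log N-1\big)\le N^{-2}.$$
Call $u$ *bad* if the second event occurs. These events are independent for sites at mutual distance more than $2\ell$.

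If more than $\lceil L^4\rceil(5\ell)^d$ sites are bad, then some $\lceil L^4\rceil$ bad sites are this far apart. By a union bound, this has probability at most $N^{-L^4}$. Since always $|\phi_u'|\le(3\ell)^d$, the claim follows. Let $\Pi_j$ project onto the configurations that satisfy (3.2).

**Step 3: Taylor approximation.** Let $m=\lceil\log_2\Omega\rceil+1$. For $0\le l\le m$ define
$$r_l=2-\frac lm,\qquad\kappa_l=e^{-(m+2-l)L^2},\qquad b_l=\max_j\sup_{|z|\le r_l}\mu_{\kappa_l}(A_j(z)).$$
Then $b_0\le\Omega$ and $\kappa_0\ge e^{-L^4}$.

Fix $l<m$, and put
$$n_l=\lceil2m(b_l+L^2)\rceil,\qquad Q=\lceil\Omega+L^2\rceil,\qquad\eta=3me^{-L^2}.$$
Let $P_j(z)$ be the Taylor polynomial of $A_j(z)$ of degree $n_l$. We claim that
$$A_j(z)-P_j(z)\ \text{ is }(\eta,Q\kappa_l)\text{-small for }|z|\le r_{l+1}.\tag{3.3}$$

Write $A_j(z)=\sum_pB_pz^p$. Cauchy's estimate gives $\|B_p\|\le e^\Omega8^{-p}$. Hence $\sum_{p\ge Q}2^p\|B_p\|\le e^{-L^2}$.

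Let $\zeta$ run over the $Q$ points $r_le^{2\pi in/Q}$. For $p<Q$,
$$\frac1Q\sum_\zeta\zeta^{-p}A_j(\zeta)=B_p+\sum_{n\ge1}r_l^{nQ}B_{p+nQ}.$$
So, up to an error of norm $2e^{-L^2}$,
$$A_j(z)-P_j(z)=\frac1Q\sum_\zeta\Big(\sum_{n_l<p<Q}(z/\zeta)^p\Big)A_j(\zeta).$$
Since $|z/\zeta|\le1-1/(2m)$, the inner sum has modulus at most $2me^{-b_l-L^2}$. By (M1), each $A_j(\zeta)$ is $(e^{b_l},\kappa_l)$-small. This proves (3.3).

**Step 4: Improving the bound.** The coefficient $B_p$ is a combination of $p$-fold nested commutators of two-site terms with $\sigma_x$. So its Pauli strings act on at most $p+1$ sites, all in $B(x,p\rho)$.

Fix $|z|\le r_{l+1}$ and let $X=\Pi_jP_{j-1}(z)\Pi_j$. Then $\|X\|\le2e^\Omega$. By (3.1) and (3.2), the frequencies of $X$ with respect to $G_j$ are bounded in modulus by
$$K=(n_l+1)\log N+L^C.$$
By (3.3), both $A_{j-1}(z)-X$ and $A_j(z)-e^{iz\delta G_j}Xe^{-iz\delta G_j}$ are $(2\eta,(Q+2)\kappa_l)$-small.

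Now apply (M2), then (M3), then (M2) again, all with $\kappa=\kappa_{l+1}$. We have $\kappa_l/\kappa_{l+1}=e^{-L^2}$, while $m,\Omega,Q,I\le e^{CL}$. Therefore
$$\mu_{\kappa_{l+1}}(A_j(z))\le\mu_{\kappa_{l+1}}(A_{j-1}(z))+2\delta K+1/I.$$
We sum over $j$, using $\mu_\kappa(\sigma_x)=0$ and $m=O(\log N)$. This gives
$$b_{l+1}\le2I\delta K+1\le\frac{C}{\log N}\,b_l+L^C\le\frac{b_l}2+L^C.$$
It follows that $b_{m-1}\le L^C$, and so $n_{m-1}+1\le L^{C_0}$ for a suitable $C_0$. The lemma follows from (3.3) with $l=m-1$, $j=I$ and $z=1$. ∎

### 3.2. Proofs of Lemmas 2.3, 2.4 and 2.5

Let $\mathsf E_S$ replace the sites in $S$ by their normalized trace. This map does not increase the norm. It is the orthogonal projection onto the operators that act trivially on $S$. Averaging over Pauli matrices, one site at a time, gives
$$\|X-\mathsf E_SX\|_2\le\sum_{w\in S}\max_p\|[X,\sigma_w^p]\|_2.\tag{3.4}$$

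*Proof of Lemma 2.3.* First consider $\Phi=\Phi^{\le\rho}$ on an interval of length at most $(\log N)^{-4}$. Apply Lemma 3.1 with $L^2$ in place of $L$. If $|u-w|>L^{2C_0}\rho$, then $[\Phi(\sigma_u),\sigma_w]$ is $(2e^{-L^2},2e^{-L^2})$-small and has norm at most $2$. So its Frobenius norm is at most $4e^{-L^2/2}$.

Let $A$ be a contraction supported on $S$, and let $w$ be at distance more than $L^{2C_0}\rho$ from $S$. Applying (3.4) to $\Phi^{-1}(\sigma_w)$ gives
$$\|[\Phi(A),\sigma_w]\|_2=\|[A,\Phi^{-1}(\sigma_w)]\|_2\le8Ne^{-L^2/2}.$$
By (3.4) again, $\Phi(A)$ is $8N^2e^{-L^2/2}$-close to a contraction supported within distance $L^{2C_0}\rho$ of $S$.

We iterate this over at most $2L^5$ intervals and take $v=L^{2C_0+6}$. Then for every $s'\in[s,t]$, the operator $\Phi^{\le\rho}_{s',t}(A)$ is $e^{-L^2/3}$-close to a contraction supported in $B(y,r+v\rho)$. This contraction commutes with all present edges longer than $\rho$. Now (1.1) finishes the proof. ∎

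*Proof of Lemma 2.4.* Let $H^>$ be the part of $H$ on edges longer than $R$. For $t=s_0\ge s_1\ge\dots\ge s_n\ge s$, define
$$Y_0=\sigma_x,\qquad Z_p=\Phi^{\le R}_{s_p,s_{p-1}}(Y_{p-1}),\qquad Y_p=i[H^>(s_p),Z_p].$$
Iterating (1.1) gives
$$\Phi_{s,t}(\sigma_x)=\sum_{p<n}\int\Phi^{\le R}_{s,s_p}(Y_p)+\int\Phi_{s,s_n}(Y_n),\tag{3.5}$$
where the integrals run over the ordered times.

The operator $Z_p$ is a combination of products of $2p-1$ Pauli matrices, each evolved by $\Phi^{\le R}$. Its coefficients have total modulus at most $N^{3p}$. By Lemma 2.2(iii), $\operatorname{tail}_{4pq}(Z_p)\le N^{Cp}e^{-L}$ for every probe. Fact (P), Lemma 2.2(i) and $R^a\ge qL^3$ now give
$$\|Y_p\|_2\le CR^{-a}pq\log N\,\|Y_{p-1}\|_2+N^{Cp}e^{-L}\le\frac{\|Y_{p-1}\|_2}{4L}+N^{Cp}e^{-L}.$$
So the last term of (3.5) has Frobenius norm at most $4^{-n}+N^{Cn}e^{-L}\le e^{-n}$, provided that $c$ is small.

The other terms of (3.5) are nested commutators of the operators $\Phi^{\le R}_{s,s_i}(H^>(s_i))$ with $\Phi^{\le R}_{s,t}(\sigma_x)$. Expand them into products of evolved Pauli matrices. The coefficients have total modulus at most $N^{4n}$.

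Replace each evolved $\sigma_u$ by its projection onto the operators supported in $B(u,vR)$. By Lemma 2.3, this changes each factor by at most $e^{-L}$ in Frobenius norm, and hence the whole sum by at most $e^{-n}$. After the replacement, a nested commutator of single edges vanishes unless each edge has an endpoint within distance $2vR$ of $x$ or of an earlier endpoint. So only centres within distance $n(2vR+\rho)\le3Lv\rho$ of $x$ remain. ∎

The time scale in Lemma 3.1 depends on $N$. For Lemma 2.5 we therefore apply it only to the short edges, for which the relevant system is much smaller.

*Proof of Lemma 2.5.* Let $t-s\le(\log L)^{-5}$, and put
$$L_1=L^3,\qquad q=2L_1(3L_1)^{C_0}+2,\qquad R=(qL_1^3)^{1/a}.$$
We first verify the hypothesis of Lemma 2.4 with $L_1$ in place of $L$.

Use Lemma 2.3 with parameter $2L_1$, together with (1.1). They show that deleting the edges that miss $B(u,v(2L_1)R)$ changes $\Phi^{\le R}_{s',t'}(\sigma_u)$ by at most $N^3e^{-2L_1}$ in Frobenius norm. Call the resulting operator $A$.

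The remaining system has cardinality and diameter at most $N'=L^C$, and $(\log L)^{-5}\le(\log N')^{-4}$. So Lemma 3.1 applies to it with parameter $3L_1$. We obtain an operator $P$, with strings on at most $(3L_1)^{C_0}$ sites, such that $A-P$ is $(e^{-3L_1},e^{-3L_1})$-small. This remains true after tensoring with the identity on the rest of $\Lambda$.

Let $G$ be a probe on $\Lambda$. Let $\Pi$ project onto the configurations in which all fields of $G$ have modulus at most $L_1$. By Hoeffding's inequality, $1-\Pi$ has rank at most $2Ne^{-L_1^2/2}\mathsf D$. So $A-\Pi P\Pi$ is $(\eta,\eta)$-small with $\eta=2e^{-3L_1}$. By (3.1), the frequencies of $\Pi P\Pi$ have modulus at most $q-2$.

Replacing $G$ by $\lfloor G\rfloor$ changes each frequency by less than one. Let $\mathcal P$ be the projection onto the frequencies of modulus more than $q-1$ with respect to $\lfloor G\rfloor$. Then $\mathcal P(\Pi P\Pi)=0$ and $\operatorname{tail}_q(A)\le\|\mathcal PA\|_2$.

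The frequencies for $\lfloor G\rfloor$ are integers of modulus at most $N^2+1$. By discrete Fourier inversion, $\mathcal P$ is a combination of $Q\le3N^2$ unitary conjugations, with coefficients of modulus at most one. Hence $\mathcal PA$ has norm at most $Q$ and is $(Q\eta,Q\eta)$-small. It follows that $\|\mathcal PA\|_2^2\le2Q^3\eta$. Altogether,
$$\operatorname{tail}_q(\Phi^{\le R}_{s',t'}(\sigma_u))\le e^{-L_1}.$$

Now apply Lemma 2.4 with $n=\lceil2L\rceil$, and then Lemma 2.2(iii). This gives
$$\operatorname{tail}_{4nq}(\Phi_{s,t}(\sigma_x))\le2e^{-n}+N^{Cn}e^{-L_1}\le e^{-L}.$$
Since $4nq\le L^C$, the lemma follows. ∎

## 4. Upper Bounds for the Scrambling Time

We prove Theorem 1.2 with a recursive random circuit. Random protocols for the Frobenius light cone appear in [6]. The doubling structure below is that of Biskup's hierarchies [3].

We use the standard description of second moments by a Markov chain [9]. For a random operator $X=\sum_Px_PP$ with $\|X\|_2=1$, the numbers $\mathbb E|x_P|^2$ form a probability distribution on Pauli strings. Conjugation by a uniformly random Pauli string makes distinct coefficients uncorrelated. After that, an independent random unitary $U$ acts on the distribution as a Markov kernel, with transition probabilities $\mathbb E|\langle P',U^\dagger PU\rangle|^2$.

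Call a site *active* in a string if the string acts there as $\sigma^1$ or $\sigma^2$. We use two kinds of layers.

- A *local layer* applies an independent uniformly random Clifford gate to each site, in time $1$. It replaces each non-identity factor by a uniformly random one. Its law is invariant under multiplication by Pauli strings, so it provides the conjugation above.
- An *Ising layer* with parameter $p\le1/2$ on a set of edges applies $\exp(-i\vartheta\sum\epsilon_{uw}\sigma_u^3\sigma_w^3)$. Here the $\epsilon_{uw}$ are independent random signs, and $\vartheta=\frac12\arcsin\sqrt p$. Inside a cube of side $\ell$ it takes time at most $\sqrt p\,\ell^\alpha$.

To find the kernel of an Ising layer, expand the exponential and average over the signs. Each edge with exactly one active endpoint then multiplies the string by $\sigma_u^3\sigma_w^3$, independently with probability $p$.

Let $\ell_0=1$, and define
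$$\ell_{n+1}=b_n\ell_n,\qquad b_n=\max\Big\{2^{n+10},\ \big\lfloor(20^{-n}\ell_n^{d-\alpha})^{1/\alpha}\big\rfloor\Big\},\qquad m_n=20^{-n}\ell_n^d\ge1.$$
Let $\mathcal C_0$ be a local layer on one site. The circuit $\mathcal C_{n+1}$ acts on a cube of side $\ell_{n+1}$ and has three stages:

1. independent copies of $\mathcal C_n$ on the $b_n^d$ subcubes of side $\ell_n$;
2. an Ising layer on all edges of the cube, with $p=1/(2m_n\ell_n^d)$;
3. fresh independent copies of $\mathcal C_n$ on the subcubes.

**Lemma 4.1.** *Started from any non-identity string on its cube, $\mathcal C_n$ produces at least $m_n$ active sites with probability at least $1/2$.*

*Proof.* Let $\delta_n$ be the largest failure probability, so that $\delta_0=1/3$. Suppose that $\delta_n\le1/2$. With probability at least $1-\delta_n$, the first stage of $\mathcal C_{n+1}$ produces a set $S$ of at least $m_n$ active sites. These sites stay active during the Ising layer.

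Each site $w\notin S$ is multiplied by $\sigma_w^3$, independently, with probability
$$\tfrac12\big(1-(1-2p)^{|S|}\big)\in\Big[\frac1{4\ell_n^d},\frac12\Big].$$
So each subcube independently carries a non-identity string with probability at least $1-e^{-1/4}>1/5$. After the third stage, each subcube independently has at least $m_n$ active sites with probability at least $1/10$.

By the Chernoff bound, at least $b_n^d/20$ subcubes succeed, except with probability $e^{-b_n/80}$. Hence $\delta_{n+1}\le\delta_n+e^{-b_n/80}$. The sum of these increments is less than $1/6$, which completes the induction. ∎

*Proof of Theorem 1.2.* Let $x$ and $y$ be opposite corners of a cube of side $\ell_{n+1}$. Let $U_1$ and $U_2$ be independent copies of $\mathcal C_n$ on the subcubes that contain $x$ and $y$. Let $E$ be an Ising layer on the edges between these two subcubes, with $p=1/(2m_n^2)$. For $U=U_1EU_2^\dagger$ we have
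$$\|[U^\dagger\sigma_xU,\sigma_y]\|_2=\big\|[E^\dagger(U_1^\dagger\sigma_xU_1)E,\ U_2^\dagger\sigma_yU_2]\big\|_2.$$
The expected square of the right side is four times the probability that the two resulting random strings anticommute.

By Lemma 4.1, with probability at least $1/4$ the active sets $S_1,S_2$ produced by $U_1,U_2$ both have size at least $m_n$. The strings anticommute exactly when $E$ selects an odd number of edges between $S_1$ and $S_2$. Given such sets, this has probability at least $(1-e^{-1})/2>1/4$. So the expected square is at least $1/4$, and some realization has a commutator of Frobenius norm at least $1/2$.

It remains to bound the time. Put $w_n=20^n\ell_{n+1}^\alpha\ell_n^{-d}$. The duration $T_n$ of $\mathcal C_n$ satisfies $T_{n+1}\le2T_n+w_n$, and $U$ takes time at most $2T_n+w_n$. Choose the least $n$ with $\ell_{n+1}\ge r+1$. Note that $\ell_n\ge2^{n^2/2}$.

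If $\alpha=d$, then $b_n=2^{n+10}$. The total time is $e^{O(n+1)}$, and $n=O(\sqrt{\log r})$.

If $\alpha<d$, then for large $n$ the second term attains the maximum in $b_n$. For these $n$ we have $w_n\le1$ and
$$\log\ell_{n+1}\ge(d/\alpha)\log\ell_n-Cn.$$
Together with $\log\ell_n\ge cn^2$, this gives $\log\ell_n\ge c(d/\alpha)^n$ for $n\ge1$. So the total time is $O(2^n)=O((\log r)^\Delta)$. ∎

## Appendix A. Bernstein's inequality and deferred proofs

Write $\operatorname{ad}X=[G,X]$. This map multiplies each matrix entry by its frequency. Since $\|G\|\le N^2/2$, all frequencies have modulus at most $N^2$.

Fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\mathsf S_K=\chi(\operatorname{ad}/K)$. By Fourier inversion there is a Schwartz function $\varphi$ with
$$\mathsf S_KX=\int\varphi(\theta)\,e^{i\theta G/K}Xe^{-i\theta G/K}\,d\theta.$$
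The frequencies of $\mathsf S_KX$ have modulus at most $2K$. Moreover,
$$\|X-\mathsf S_KX\|_2\le\operatorname{tail}_K(X),\qquad\|\mathsf S_KX\|\le C\|X\|,\qquad\|[G,\mathsf S_KX]\|\le CK\|X\|,\tag{A.1}$$
where the last bound follows by integration by parts.

*Proof of Lemma 2.2.* (i) Split $X$ into the frequencies of modulus at most $K$ and the rest.

(ii) Write $X=X'+E$ with $\|X'\|\le b$ and $\|E\|_2\le\eta$. Then $X$ is $2\eta$-close to $\mathsf S_KX'$. So $[G,X]$ is $2N^2\eta$-close to $[G,\mathsf S_KX']$, and (A.1) applies.

(iii) Replace the factors $X_i$ by $\mathsf S_KX_i$ one at a time. By (A.1) the total error is at most $C^m\eta$. Frequencies add under multiplication, so those of the new product have modulus at most $2mK$.

(iv) Obtain $Y(s)$ from the anti-Hermitian operator $[G,V(s)]$ by clipping its eigenvalues at modulus $K$. This is the closest operator of norm at most $K$, so it is $\eta$-close to $[G,V(s)]$. Put $\delta=N^{-3}$ and
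$$g(\omega)=\frac{\chi(\omega/K)-\chi(\omega/\delta)}\omega,\qquad V'=\mathsf S_\delta V+g(\operatorname{ad})Y.$$
The function $g$ is real, odd and bounded by $N^3$. In particular $V'$ is Hermitian. Since $\mathsf S_KV=\mathsf S_\delta V+g(\operatorname{ad})[G,V]$, the operator $V'$ is $2N^3\eta$-close to $V$. Hence the unitary $W'$ generated by $V'$ is $2TN^3\eta$-close to $W$.

By (A.1), the commutator $[G,V']=[G,\mathsf S_\delta V]+(\mathsf S_K-\mathsf S_\delta)Y$ has norm at most $CK$. All the operators $\operatorname{ad}^jV'$ are fixed by $\mathsf S_{2K}$. So (A.1) gives $\|\operatorname{ad}^jV'\|\le(CK)^j$ for $j\ge1$.

For $y=\pm1/(CK(T+1))$, it follows that
$$\|e^{yG}V'e^{-yG}-V'\|\le\frac2{T+1}.$$
Since $V'$ is Hermitian, Grönwall's inequality yields $\|e^{yG}W'e^{-yG}\|\le e^2$. This conjugation multiplies an entry of frequency $\omega$ by $e^{y\omega}$. Using both signs of $y$, we obtain $\operatorname{tail}_{L/|y|}(W')\le2e^{2-L}$.

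(v) Apply (1.2) with $p=2L$, and then Markov's inequality. At most a fraction $e^{-2L}$ of the eigenvalues of $V$ exceed $2eL\|V\|_2$ in modulus. Setting these eigenvalues to zero proves the first claim.

For the second claim, let $\Pi$ be the spectral projection of $G$ onto the eigenvalues of modulus at most $2eL\|G\|_2$. Then $X$ is $2e^{-L}$-close to $\Pi X\Pi$, whose frequencies have modulus at most $4eL\|G\|_2$. ∎
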